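\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[lmargin=1in,rmargin=1in,tmargin=1in,bmargin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Par}{Par}
\DeclareMathOperator{\SPar}{SPar}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\bDM}{\overline{\mathrm{DM}}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Conv}{\mathop{\boxplus}}
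\def\AA{\mathbb A}\def\CC{\mathbb C}\def\GG{\mathbb G}\def\HH{\mathbb H}
\def\PP{\mathbb P}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\cC{\mathcal C}\def\cH{\mathcal H}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cS{\mathcal S}\def\cZ{\mathcal Z}
\def\fb{\mathfrak b}\def\fc{\mathfrak c}\def\fg{\mathfrak g}\def\ft{\mathfrak t}\def\fX{\mathfrak X}
\def\sG{\mathsf G}\def\sH{\mathsf H}\def\sK{\mathsf K}\def\sP{\mathsf P}\def\sS{\mathsf S}

\title[Motives of stacks of Higgs bundles]{Voevodsky motives of stacks of Higgs bundles on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the motive of the stack of semistable Higgs bundles of any rank and degree, relative to the Hitchin base and in every characteristic, in terms of the smooth moduli spaces of degree one. This lifts the purity, integrality and $\chi$-independence theorems for Higgs bundles to Voevodsky motives with rational coefficients. The formula also holds for Higgs bundles with simple poles and for one-dimensional sheaves on the projective plane.
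\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve over a perfect field $k$. Fix a possibly empty sum $D$ of distinct rational points, and put $L=\omega_C(D)$ and $\ell=\deg L$. We write $\cH_{n,d}$ for the stack of semistable Higgs bundles $(E,\phi:E\to E\otimes L)$ of rank $n$ and degree $d$, and
\[ h:\cH_{n,d}\to A_n:=\bigoplus_{i=1}^n H^0(C,L^{\otimes i}) \]
for its Hitchin map. If $n$ and $d$ are coprime, then $\cH_{n,d}\simeq M_{n,d}\times B\GG_m$ for a smooth variety $M_{n,d}$ which is proper over $A_n$. Otherwise there are strictly semistable objects, and for $D=0$ the stack is in general singular.

Donaldson--Thomas theory makes two predictions about these stacks. The first, \emph{integrality}, is that for a fixed slope their homology is a symmetric algebra on certain finite pieces, the BPS spaces, tensored with the homology of $B\GG_m$. The second, \emph{$\chi$-independence}, is that the BPS spaces do not depend on the degree. For point counts, both follow from work of Mozgovoy--Schiffmann \cite{MozS} and Mellit \cite{Mellit}; see also \cite{GWZ} for coprime degrees. Over $\CC$, they are known for Hodge modules on the Hitchin base. Here $\chi$-independence is due to Maulik and Shen \cite{MS} for $D\neq0$ and to Kinjo and Koseki \cite{KK} for $D=0$, while purity and integrality for $D=0$ are proved in \cite{Davison,KK,DHSM}. Recently, $\chi$-independence was extended to symplectic surfaces in \cite{DHKSV}.

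For motives, $\chi$-independence has been established in coprime degrees. Hoskins and Pepin Lehalleur \cite{HPL_mirror} showed that the Chow motive of $M_{n,d}$ does not depend on $d$, and Maulik, Shen and Yin \cite{MSY} proved this over $\CC$ for relative Chow motives over $A_n$. In this paper, we treat all degrees and all characteristics. The result is a Higgs counterpart of the formulae for stacks of coherent sheaves in \cite{HPL_coh}.

To state it, we define a motive over the Hitchin base by
\[ \sH_{n,d}:=h_!\QQ\{\ell\tbinom n2\}\in\DM(A_n,\QQ),\qquad\text{where }\QQ\{i\}:=\QQ(i)[2i]. \]
Multiplication of characteristic polynomials is a finite morphism $A_m\times A_{m'}\to A_{m+m'}$, and we write $X\boxplus Y$ for the pushforward of $X\boxtimes Y$ along it. For $X\in \DM(A_m,\QQ)$, let $\sS^a(X)$ be the summand of $X^{\boxplus a}$ on which $S_a$ acts by $\sgn^{\ell m}$. This is the symmetric power if $\ell m$ is even (in particular, if $D=0$) and the exterior power otherwise. Finally, let $\Lambda(n,d)$ be the set of sequences $a=(a_m)_{m\geq1}$ of non-negative integers such that $\sum_m ma_m=n$ and $a_m=0$ unless $md/n\in\ZZ$.

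\begin{thm}\label{main thm}
Assume that $C$ has at least two rational points.
\begin{enumerate}
\item (Theorem \ref{thm higgs}) For all $n>0$ and $d\in\ZZ$, there is an isomorphism in $\DM(A_n,\QQ)$
\[ \sH_{n,d}\simeq\bigoplus_{a\in\Lambda(n,d)}\ \Conv_{m\geq1}\sS^{a_m}\Big(h_*\QQ_{M_{m,1}}\{\ell\tbinom m2+1\}\otimes M(B\GG_m)\Big). \]
\item (Theorem \ref{thm coprime}) If $n$ and $d$ are coprime, then $h_*\QQ_{M_{n,d}}\simeq h_*\QQ_{M_{n,1}}$ in $\DM(A_n,\QQ)$.
\item (Theorem \ref{thm plane}) The analogue of \emph{(1)}, with $\ell=1$, holds for the stacks of semistable one-dimensional sheaves on $\PP^2$, over the whole linear system $|\cO(n)|$.
\end{enumerate}
\end{thm}

Thus $\sH_{n,d}$ is pure, and a single relative Chow motive, that of $M_{n,1}$, serves as the BPS motive in rank $n$ and every degree. Pulling back to a point of $A_n$ gives a formula for every Hitchin fibre, however singular or non-reduced the spectral curve is. Pushing forward to $k$ computes the motive with compact supports of $\cH_{n,d}$, and hence its rational Chow groups, from the motives of the $M_{m,1}$. For $D=0$, the latter are generated by the motive of $C$ by \cite{HPL_higgs}.

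The proof does not use the cohomological theorems above, nor support theorems, vanishing cycles or $p$-adic integration. We allow simple poles at two or more points and add full flags there. By the theorem on small maps of stacks in \cite{HPL_coh}, a product $W$ of symmetric groups acts on the motive of this parabolic stack, and $\sH_{n,d}$ is recovered from one isotypic component. For generic parabolic weights, all Harder--Narasimhan factors are stable and move in families which are smooth over their spaces of residues. This allows us to determine the $W$-action at the generic point of each stratum (Theorem \ref{thm equivariant}), which gives integrality. For generic residues, the spectral curves are integral. The Hecke modifications at the various eigenvalues then differ by translations in a connected group scheme, and these act unipotently on motives by \cite{AHP}. Their sum is therefore a $W$-equivariant isomorphism which raises the degree by one (Proposition \ref{prop hecke}).

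Several of these ideas have a history. Deforming to generic residues goes back to Crawley-Boevey and Van den Bergh \cite{CBVdB}, and it is combined with Weyl group actions in \cite{HLRV,DGT,HMMS}. Algebraic cycles are specialised along this deformation, in coprime degree, in \cite{MSY}. The joint action of Weyl groups and Hecke modifications is that of Yun's global Springer theory \cite{Yun}, and a Hecke operator of length one also gives the isomorphism in \cite{DHKSV}.

The isomorphisms we obtain depend on choices, and we do not compare them with a Hall algebra product. The method needs poles, so it does not cover the K3 and abelian surfaces of \cite{DHKSV}.

\subsection*{Conventions and motivic set-up}

\subsubsection*{Stacks}
All stacks in this paper are quotient stacks of finite type over a field. Sub-Higgs bundles are saturated.

\subsubsection*{Categories of motives}
We abbreviate $\DM(\fX,\QQ)$ to $\DM(\fX)$ and use the six operations for stacks of \cite[Appendix A]{Khan}, as in \cite{HPL_coh}. Morphisms and group actions are taken in the triangulated homotopy category. We use freely that $\DM$ is continuous and invariant under universal homeomorphisms \cite{CD}, and that pullbacks to geometric points are jointly conservative \cite[Proposition 3.24]{Ayoub}. For a morphism $f$ of relative dimension $r$ between smooth stacks, we have $f^!\QQ\simeq\QQ\{r\}$. If $f$ is a vector bundle stack, then $f_!\QQ\simeq\QQ\{-r\}$ by the proof of \cite[Proposition 3.2]{HPL_coh}. The $!$-pushforward of $\QQ$ from $B\GG_m$ to the point is $M(B\GG_m)\{1\}$, where $M(B\GG_m)\simeq\bigoplus_{i\geq0}\QQ\{i\}$.

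\section{Specialisation and translations of relative motives}\label{sec motives}

In this section, we prove two general results: a specialisation principle for morphisms of relative motives, and the unipotence of translations.

\subsection{Specialisation}
Let $p:A\to T$ be a morphism of $k$-varieties. For a geometric point $c$ of $T$, a subscript $c$ denotes pullback to the fibre $p^{-1}(c)$.

\begin{defn}
A motive in $\DM(A)$ is \emph{pure} if it is a direct factor of a direct sum of motives $g_*\QQ_Z\{i\}$, where $Z$ is a smooth $k$-variety and $g:Z\to A$ is proper. Given an affine space $V$ with a finite morphism to $T$, a motive is \emph{$V$-smooth} if it is a direct sum of such motives in which each $Z$ has a smooth $T$-morphism to $V$.
\end{defn}

\begin{lemma}\label{lemma pure}
Let $X,Y\in\DM(A)$ be pure. Then $\Hom(X,Y[1])=0$, and every morphism from $X$ to $Y$ over an open subset of $A$ extends to $A$.
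\end{lemma}
\begin{proof}
The motives $g_*\QQ_Z$ are compact, so we may take $X=g_*\QQ_Z$ and $Y=g'_*\QQ_{Z'}\{i\}$ with $Z'$ connected. Then
\[ \Hom(X,Y[j])\simeq\CH_{\dim Z'-i}(Z\times_AZ',-j)_\QQ, \]
compatibly with restriction to open subsets of $A$ (see \cite{Jin}). This group is zero for $j=1$. For $j=0$ it is a Chow group, and restriction to an open subset is surjective.
\end{proof}

\begin{lemma}\label{lemma rigid}
Let $u:X\to Y$ be a morphism with $X$ pure and $Y$ $V$-smooth. Let $\eta$ be a geometric generic point of the image of $V$ in $T$. If $u_\eta=0$, then $u_c=0$ for every geometric point $c$ of $T$.
\end{lemma}
\begin{proof}
We may assume that $X$ is compact and, after a twist, that $Y=g_*\QQ_Z$ with $Z\to V$ smooth. Let $v:g^*X\to\QQ_Z$ be adjoint to $u$. By proper base change, $u_c=0$ if and only if $v$ vanishes on the fibre $Z_t$ for each of the finitely many points $t$ of $V$ above $c$. Hence $v$ vanishes on the geometric generic fibre of $Z\to V$. By continuity and a transfer argument, it vanishes over a dense open $V^\circ\subset V$.

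Now let $t$ be any geometric point of $V$, and extend scalars to make it rational. Choose a line through $t$ which meets $V^\circ$, and let $R$ be the open subset of this line formed by $t$ and the points in $V^\circ$. Let $i:Z_t\hookrightarrow Z_R$ be the inclusion. The restriction of $v$ to $Z_R$ vanishes outside $Z_t$, so it factors through the counit $i_*i^!\QQ\to\QQ$. As $Z_R\to R$ is smooth, the pullback of this counit to $Z_t$ comes from a morphism $\QQ\{-1\}\to\QQ$ over the point $t$. Such a morphism is zero because $\CH^1(t)=0$.
\end{proof}

\begin{defn}
A morphism $u$ in $\DM(A)$ is \emph{negligible} if $u_c=0$ for every geometric point $c$ of $T$. We let $\bDM(A)$ be the idempotent completion of the additive quotient of $\DM(A)$ by the ideal of negligible morphisms.
\end{defn}

\begin{lemma}\label{lemma lift}
Two objects of $\DM(A)$ which are isomorphic in $\bDM(A)$ are isomorphic in $\DM(A)$.
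\end{lemma}
\begin{proof}
Any lift of the isomorphism is invertible on all geometric fibres of $p$, and hence is invertible.
\end{proof}

\begin{cor}\label{cor sp}
Let $X$ and $Y$ be $V$-smooth, and let $T^\circ\subset T$ be an open subset meeting the image of $V$. Every morphism $u$ from $X$ to $Y$ over $p^{-1}(T^\circ)$ extends to $A$. The class $\spe(u)$ of an extension in $\bDM(A)$ depends only on $u_\eta$. In particular, $\spe$ preserves sums, compositions and identities.
\end{cor}
\begin{proof}
This combines Lemmas \ref{lemma pure} and \ref{lemma rigid}.
\end{proof}

\subsection{Translations}

\begin{lemma}\label{lemma unipotent}
Let $S$ be a $k$-variety, and let $G$ be a smooth commutative $S$-group scheme of finite type with connected fibres. Suppose that $G$ acts on a proper $S$-scheme $g:Z\to S$. Then every section $a\in G(S)$ acts unipotently on $g_*\QQ_Z\in\DM(S)$.
\end{lemma}
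\begin{proof}
Let $M_S(G)$ be the homological motive of $G$, with the algebra structure given by the group law. By smooth base change, the pushforward of $\QQ$ along $G\times_SZ\to S$ is $\underline{\Hom}(M_S(G),g_*\QQ_Z)$. Pullback along the action therefore makes $g_*\QQ_Z$ a module over $M_S(G)$, and $a$ acts by multiplication with $[a]:\QQ_S\to M_S(G)$.

By \cite[Theorem 3.3]{AHP}, there is a motive $M_1(G/S)$ and an isomorphism of Hopf algebras $M_S(G)\simeq\bigoplus_{i\geq0}\Sym^iM_1(G/S)$, in which the terms vanish for $i\gg0$. Thus the augmentation ideal is nilpotent. Since $[a]-[0]$ factors through this ideal, it acts nilpotently.
\end{proof}

\section{The stack of parabolic Higgs bundles}\label{sec parabolic}

From now on, we assume that $C$ has at least two rational points. Choose a finite set $\Sigma\subset C(k)$ with $D\subset\Sigma$ and $|\Sigma|\geq2$, and put
\[ D'=\Sigma\setminus D,\qquad L'=\omega_C(\Sigma),\qquad \ell'=\deg L'=\ell+|D'|. \]
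Let $h':\cH'_{n,d}\to A'_n$ be the Hitchin map for semistable Higgs bundles with values in $L'$. The stack $\cH'_{n,d}$ is smooth, because the obstruction space at $E$ is dual to the space of Higgs morphisms $E\to E(-\Sigma)$, which is zero by semistability. We identify $\cH_{n,d}$ with the closed substack where the residues vanish along $D'$, and write $\iota:A_n\hookrightarrow A'_n$ for the corresponding inclusion.

Put $I=\Sigma\times\{1,\dots,n\}$, $W=W_n=S_n^{\Sigma}$ and $\fc_n=\AA^I/W$. The characteristic polynomials of the residues define a morphism $p:A'_n\to\fc_n$, and we form $\bDM(A'_n)$ with respect to $p$. The preimage in $A'_m\times A'_{m'}$ of a geometric fibre of $A'_{m+m'}\to\fc_{m+m'}$ is, up to nilpotents, a finite disjoint union of products of fibres. Hence the convolution $\boxplus$, defined as in the introduction, descends to the categories $\bDM(A'_n)$.

Let $\cP=\cP_{n,d}$ be the stack of objects $(E,\phi)$ of $\cH'_{n,d}$ equipped, for each $x\in\Sigma$, with a full flag $E_x=E^1_x\supset\dots\supset E_x^{n+1}=0$ preserved by the residue of $\phi$. We use the letter $f$ for the morphism to the Hitchin base from $\cP$ and from the related stacks below. The aim of this section is to compute
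\[ \sK:=f_!\QQ_{\cP}\{\ell'\tbinom n2\}\in\DM(A'_n) \]
together with an action of $W$, which we now describe.

\subsection{The Springer action}\label{sec springer}
Let $G=\GL_n$, with Borel subgroup $B$ and Lie algebras $\fg\supset\fb$. The morphism $\nu:[\fb/B]\to[\fg/G]$ is proper, representable and small, and it is an $S_n$-torsor over the regular semisimple locus. By \cite[Theorem 2.12]{HPL_coh}, the action by deck transformations extends to an $S_n$-action on $\nu_*\QQ\simeq\nu_!\nu^!\QQ$ whose invariant part is $\QQ$.

\begin{lemma}\label{lemma sign}
The restriction of $(\nu_*\QQ)^{\sgn}$ to the nilpotent locus is the pushforward of $\QQ\{-\binom n2\}$ from $[0/G]$.
\end{lemma}
\begin{proof}
The Springer fibre $F_e$ of a nilpotent matrix $e$ has an affine paving \cite{Spaltenstein}. The stalk of $\nu_*\QQ$ at $e$ is thus a finite sum of motives $\QQ\{i\}$, and its isotypic components can be read off from the \'etale realisation. There the action is the Springer action, as $\nu$ is small. The restriction $H^*(G/B)\to H^*(F_e)$ is equivariant and surjective \cite{Spaltenstein,HS}, and the sign component of $H^*(G/B)$ is its top degree part. Since $\dim F_e<\binom n2$ for $e\neq0$, the sign component vanishes at these points. Over $[0/G]$, the morphism $\nu$ is a flag bundle. Its trace $\nu_*\QQ\to\QQ\{-\binom n2\}$ restricts to an isomorphism on the sign component, as we can check this on the stalk.
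\end{proof}

The stack $\cP$ is the base change of $\nu^\Sigma$ along the residue map $\res:\cH'_{n,d}\to[\fg/G]^\Sigma$. Therefore $\sK\simeq h'_!\res^*(\nu_*\QQ)^{\boxtimes\Sigma}\{\ell'\binom n2\}$ carries an action $\rho$ of $W$. Let $\fc_n^{\mathrm{reg}}\subset\fc_n$ be the locus where each residue has distinct eigenvalues. Over it, a flag is the same as an ordering of the eigenvalues, the morphism $\cP\to\cH'_{n,d}$ is a $W$-torsor, and $\rho$ is given by deck transformations.

Let $\psi$ be the character of $W$ which is the sign on the factors indexed by $D'$ and is trivial on those indexed by $D$. Let $i$ be the inclusion of the closed subset of $A'_n$ where all eigenvalues along $D'$ are zero. For an object $X$ of $\DM(A'_n)$ or $\bDM(A'_n)$ with a $W$-action, we put
\[ \Theta(X):=i_*i^*(X^\psi). \]
The functor $i_*i^*$ preserves negligible morphisms and commutes with $\boxplus$. By Lemma \ref{lemma sign} and base change, we have
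\begin{equation}\label{eq theta}
\Theta(\sK)\simeq\iota_*h_!\QQ\{(\ell'-|D'|)\tbinom n2\}=\iota_*\sH_{n,d}.
\end{equation}

\subsection{The Harder--Narasimhan stratification}
We consider Higgs bundles with residue-invariant filtrations at each $x\in\Sigma$, indexed by $\{1,\dots,n+1\}$, whose graded pieces have dimension at most one. The \emph{type} of such an object $E$ is the set $J\subset I$ of pairs $(x,i)$ with $E_x^i\neq E_x^{i+1}$. Sub-Higgs bundles and quotients carry the induced filtrations, and the type of $E$ is the disjoint union of the types of a subobject and its quotient. By the residue theorem, the eigenvalues of the residues on the graded pieces form a point of
\[ \ft_J:=\Big\{t\in\AA^J:\sum_{\alpha\in J}t_\alpha=0\Big\}. \]

For two such objects, let $\Par(E,F)$ be the sheaf of homomorphisms sending each $E_x^i$ into $F_x^i$, and let $\SPar(E,F)$ be the sheaf of those sending each $E^i_x$ into $F_x^{i+1}$. Morphisms, extensions and deformations are governed by the complex
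\[ \cC(E,F):=[\Par(E,F)\to\Par(E,F)\otimes L'] \]
in degrees $0$ and $1$ (see \cite{Yok95}); we write $\HH^j(E,F)$ for its hypercohomology. Its Euler characteristic is $-\ell'\operatorname{rk}(E)\operatorname{rk}(F)$. Since $\Par(E,F)^\vee\simeq\SPar(F,E)(\Sigma)$, its Serre dual is the complex $[\SPar(F,E)\to\SPar(F,E)\otimes L']$. If the types of $E$ and $F$ are disjoint, then $\SPar(F,E)=\Par(F,E)$, and so
\begin{equation}\label{eq serre}
\HH^j(E,F)^\vee\simeq\HH^{2-j}(F,E).
\end{equation}
This duality also holds in families.

A \emph{block} is a subset $J\subset I$ which has the same number $n_J>0$ of elements over each $x\in\Sigma$, with $n_Jd/n\in\ZZ$. Choose rational parabolic weights $0<\theta_{x,1}<\dots<\theta_{x,n}\ll1$ such that the numbers
\[ \theta(J):=\frac1{n_J}\sum_{\alpha\in J}\theta_\alpha \]
are distinct for distinct blocks. As the weights are small, an object of slope $d/n$ and type $J$ is parabolic stable exactly when the underlying Higgs bundle is semistable and $\theta(J')<\theta(J)$ for the type $J'$ of each non-zero proper sub-Higgs bundle of slope $d/n$. Parabolic semistability is the same condition. Let $\cN_J$ be the stack of these stable objects.

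\begin{lemma}\label{lemma smooth}
We have $\cN_J\simeq N_J\times B\GG_m$, where $N_J$ is a (possibly empty) variety which is proper over $A'_{n_J}$ and smooth over $\ft_J$.
\end{lemma}
\begin{proof}
The coarse moduli space $N_J$ exists and has a proper Hitchin map by \cite{Yok93}. The $\GG_m$-gerbe $\cN_J\to N_J$ is trivialised by any graded piece of a flag. A stable object $E$ has only scalar endomorphisms, and no non-zero scalar lies in $\SPar(E,E)$. Hence $\HH^2(E,E)=0$ and $\cN_J$ is smooth. The subcomplex $\cC_0=[\Par(E,E)\to\SPar(E,E)\otimes L']$ of $\cC(E,E)$ is its own Serre dual, so $\HH^2(\cC_0)$ is one-dimensional. In the exact sequence
\[ \HH^1(E,E)\to T\AA^J\to\HH^2(\cC_0), \]
the first arrow is the differential of the eigenvalue map. Its image has codimension at most one, so it is the tangent space of $\ft_J$.
\end{proof}

For a partition $\pi$ of $I$ into blocks, number the blocks so that $\theta(J_1)>\dots>\theta(J_s)$, and put
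\[ \cZ_\pi:=\prod_{J\in\pi}\cN_J,\qquad \ft_\pi:=\prod_{J\in\pi}\ft_J\subset\AA^I,\qquad r_\pi:=\ell'\sum_{j<j'}n_{J_j}n_{J_{j'}}. \]
We also define
\[ \sK_J:=f_!\QQ_{\cN_J}\{\ell'\tbinom{n_J}2\}\in\DM(A'_{n_J}),\qquad \sK_\pi:=\Conv_{J\in\pi}\sK_J\in\DM(A'_n). \]
By Lemma \ref{lemma smooth}, the motive $\sK_\pi$ is $\ft_\pi$-smooth.

Let $\overline{\cS}_\pi$ be the stack of objects of $\cP$ together with a filtration by sub-Higgs bundles whose successive quotients $E_1,\dots,E_s$ have slope $d/n$ and types $J_1,\dots,J_s$. It is representable and proper over $\cP$; indeed, a quotient Higgs sheaf of slope $d/n$ of a semistable Higgs bundle of that slope has no torsion, and we take $\overline{\cS}_\pi$ to parametrise filtered quotients, in which case the filtrations on the $E_j$ are part of the data and are only required to be compatible with the maps. Let $\cS_\pi\subset\overline{\cS}_\pi$ be the locus where these filtrations are the induced ones and all $E_j$ are stable. Thus $\cS_\pi$ is the stack of Harder--Narasimhan filtrations of type $\pi$.

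\begin{prop}\label{prop HN}
We have $f_!\QQ_{\cS_\pi}\{\ell'\binom n2\}\simeq\sK_\pi$, and the Harder--Narasimhan stratification of $\cP$ gives a filtration of $\sK$ with these graded pieces. This filtration splits, so that $\sK\simeq\bigoplus_\pi\sK_\pi$ is pure.
\end{prop}
\begin{proof}
Since the weights are small, the parabolic Harder--Narasimhan factors of a point of $\cP$ have slope $d/n$. By the choice of $\theta$, they are stable, and the Harder--Narasimhan polygon determines their types. By semicontinuity of the polygon, the strata can be ordered so that each initial union is open. The morphism from $\cS_\pi$ to the corresponding stratum is a representable universal homeomorphism, because Harder--Narasimhan filtrations are unique and specialise in families with constant polygon.

For $j<j'$, stability gives $\HH^0(E_j,E_{j'})=0$, and so $\HH^2(E_{j'},E_j)=0$ by \eqref{eq serre}. Building the extension one step at a time, we see that $\cS_\pi\to\cZ_\pi$ is an iterated vector bundle stack of relative dimension $r_\pi$. As $\ell'\binom n2-r_\pi=\ell'\sum_J\binom{n_J}2$, this proves the first isomorphism. The localisation triangles give the filtration, and they split one after another by Lemma \ref{lemma pure}.
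\end{proof}

We fix such a splitting and write $\sigma_\pi:\sK_\pi\to\sK$ for the inclusions. By construction, $\sigma_\pi$ factors through the step of the filtration whose last stratum is $\pi$, and there it is a section of the restriction to that stratum.

\subsection{Generic residues}
Let $\ft^\circ_\pi\subset\ft_\pi$ be the open subset defined by two conditions:
\begin{enumerate}[label=(\alph*)]
\item the coordinates over each $x\in\Sigma$ are distinct;
\item a subset $J'\subset I$ satisfies $\sum_{\alpha\in J'}t_\alpha=0$ only if it is a union of blocks of $\pi$.
\end{enumerate}
A linear form vanishes on $\ft_\pi$ if and only if its coefficients are constant on each block. Every block has elements over at least two points of $\Sigma$, so none of the forms excluded in (a) and (b) vanishes identically on $\ft_\pi$. Hence $\ft_\pi^\circ$ is dense, in any characteristic.

Let $\fc^\circ_\pi\subset\fc_\pi\subset\fc_n$ be the images of $\ft^\circ_\pi\subset\ft_\pi$. These depend only on the $W$-orbit of $\pi$. By (b), a point of $\ft_\pi^\circ$ determines $\pi$, the preimage of $\fc_\pi^\circ$ in $\ft_\pi$ is $\ft^\circ_\pi$, and $\fc^\circ_\pi$ is open in $\fc_\pi$. Moreover,
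\begin{equation}\label{eq closure}
\fc_{\pi'}\subset\fc_\pi\quad\Longrightarrow\quad\pi'\in W\pi\ \text{ or }\ |\pi'|>|\pi|.
\end{equation}

Consider first the trivial partition $\{I\}$. Let $A_n^\circ\subset A'_n$ be the preimage of $\fc^\circ_{\{I\}}$, which is open since $p$ lands in $\fc_{\{I\}}$. By the residue theorem, a Higgs bundle over $A_n^\circ$ has no non-zero proper sub-Higgs bundle. Thus $\cN_I$ and $\cP$ have the same restriction $\cP^\circ_{n,d}$ to $A_n^\circ$. This stack is independent of the weights, and $W$ acts on it by reordering the eigenvalues.

\begin{defn}
We let $\sP_{n,d}$ be the object $\sK_I$ of $\bDM(A'_n)$, with the $W$-action obtained by applying Corollary \ref{cor sp} to the action on $\cP^\circ_{n,d}$.
\end{defn}

By the same corollary, different weights give canonically isomorphic equivariant objects. In particular, if $J$ is a block with $n_J=m$, the order-preserving bijection $J\simeq\Sigma\times\{1,\dots,m\}$ identifies $\sK_J$ with $\sP_{m,md/n}$ in $\bDM(A'_m)$.

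The $W$-orbits of partitions into blocks are indexed by $a\in\Lambda(n,d)$, where $a_m$ is the number of blocks with $n_J=m$. The stabiliser of such a partition is
\[ W_a\simeq\prod_m W_m^{a_m}\rtimes S_{a_m}, \]
where $S_{a_m}$ permutes the blocks by order-preserving bijections. Let $\varepsilon_a$ be the character of $W_a$ which is trivial on each $W_m$ and equals $\sgn^{\ell'm}$ on $S_{a_m}$. The following is the main result of this section.

\begin{thm}\label{thm equivariant}
In $\bDM(A'_n)$, there is a $W$-equivariant isomorphism
\[ \sK\simeq\bigoplus_{a\in\Lambda(n,d)}\Ind_{W_a}^W\Big(\varepsilon_a\otimes\Conv_m\sP_{m,md/n}^{\boxplus a_m}\Big). \]
\end{thm}
\begin{proof}
For an orbit $O$ of partitions, put $\sK_O=\bigoplus_{\pi\in O}\sK_\pi$, with inclusion $\sigma_O:\sK_O\to\sK$. The spaces $\ft_\pi$ for $\pi\in O$ are isomorphic over $\fc_n$, so $\sK_O$ is $V$-smooth for $V$ any one of them. We write $\fc_O$, $\fc_O^\circ$ and $r$ for the common values of $\fc_\pi$, $\fc^\circ_\pi$ and $r_\pi$.

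\smallskip
\noindent\emph{Step 1: the action is triangular.}
If $\fc_{O'}\not\subset\fc_O$, then $\sK_O$ vanishes over the generic point of $\fc_{O'}$. By Lemma \ref{lemma rigid},
\begin{equation}\label{eq negligible}
\text{every morphism }\sK_O\{i\}\to\sK_{O'}\text{ is negligible if }\fc_{O'}\not\subset\fc_O.
\end{equation}
By \eqref{eq closure}, the matrices of the $\rho(w)$ in $\bDM(A'_n)$ are therefore triangular for the ordering of orbits by number of blocks. Their diagonal entries define actions $\rho_O$ on the $\sK_O$. If $\rho'=\bigoplus_O\rho_O$, then $|W|^{-1}\sum_w\rho(w)\rho'(w)^{-1}$ is unipotent and intertwines $\rho'$ with $\rho$. It remains to identify $\rho_O$ for a fixed orbit $O$.

\smallskip
\noindent\emph{Step 2: the strata over generic residues.}
Let $U\subset A'_n$ be the preimage of the open set $\fc_n^{\mathrm{reg}}\setminus(\fc_O\setminus\fc^\circ_O)$. The stack $\cP_U$ is smooth. For $\pi\in O$, the restrictions $\cZ^\circ_\pi$ and $\cS^\circ_\pi$ of $\cZ_\pi$ and $\cS_\pi$ to $U$ are their parts over $\ft^\circ_\pi$.

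Over $U$, the residues have distinct eigenvalues, so the type of a sub-Higgs bundle records which eigenvalues it contains, and is locally constant in families. By (b), an object whose type is a block of $\pi$ has no non-zero proper sub-Higgs bundle over $\ft_\pi^\circ$, and is in particular stable. Hence $\cS^\circ_\pi$ parametrises all filtrations by sub-Higgs bundles of slope $d/n$ with quotients of types $J_1,\dots,J_s$. It is open and closed in a relative flag Quot scheme of Higgs sheaves, and so is proper over $\cP_U$.

The factors $E_j$ are simple and have different eigenvalues. By \eqref{eq serre}, we deduce that
\[ \HH^0(E_j,E_{j'})=\HH^2(E_j,E_{j'})=0\qquad\text{for }j\neq j'. \]
The proper morphism $\cS_\pi^\circ\to\cP_U$ is therefore unramified as well as universally injective, so it is a closed immersion of smooth stacks. Along the section $\cZ^\circ_\pi\to\cS_\pi^\circ$ given by direct sums, its normal bundle is
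\[ \bigoplus_{j<j'}\HH^1(E_j,E_{j'}). \]
Let $e_\pi\in\CH^r(\cZ^\circ_\pi)_\QQ$ be the top Chern class of this bundle, and let $e:\sK_O\{-r\}\to\sK_O$ be the morphism over $U$ given by multiplication with the $e_\pi$.

We claim that $e$ has a section. Write $\cZ_\pi^\circ=Z\times B\GG_m^s$ with $Z$ a variety, and let $u_1,\dots,u_s$ be the first Chern classes of the factors $B\GG_m$. Then $e_\pi=e'+e''$, where
\[ e'=\prod_{j<j'}(u_{j'}-u_j)^{\ell'n_{J_j}n_{J_{j'}}} \]
and $e''$ is a polynomial in the $u_j$ with coefficients in the nilpotent ideal $\CH^{>0}(Z)_\QQ$. The action of $e'$ on $M(B\GG_m^s)$ is the graded transpose of multiplication by a non-zero polynomial. It thus has a section $v$, which commutes with the action of $\CH^*(Z)_\QQ$. Then $e_\pi v=\id+e''v$ is unipotent, which proves the claim.

The group $W$ acts on $\cZ_O^\circ:=\coprod_{\pi\in O}\cZ_\pi^\circ$ by relabelling eigenvalues. Let $w_*$ denote the induced action on $\sK_O$ over $U$. By \eqref{eq serre}, reversing the order of two blocks replaces the corresponding summand of the normal bundle by its dual. Consequently
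\[ w^*e_{w\pi}=\varepsilon(w,\pi)e_\pi,\qquad\varepsilon(w,\pi):=\prod(-1)^{\ell'n_Jn_{J'}}, \]
where the product runs over the pairs $\{J,J'\}\subset\pi$ whose order is reversed by $w$. Define $w_\sharp$ to be $\varepsilon(w,\pi)w_*$ on the summand $\sK_\pi$. Over $U$, we then have
\begin{equation}\label{eq euler}
e\circ w_*=w_\sharp\circ e.
\end{equation}

\smallskip
\noindent\emph{Step 3: the diagonal entries.}
Over $U$, restriction to the closed substacks $\cS_\pi^\circ$ defines a morphism $\gamma:\sK\to\sK_O$. The composite $\tau=\gamma\sigma_O$ is triangular for the order of the strata, with identities on the diagonal. Hence it is an automorphism of $\sK_O$ over $U$.

The direct sum morphism $\cZ^\circ_O\to\cP_U$ is $W$-equivariant, and it has relative dimension $-2r$. By covariance of $f_!f^!\QQ$, it induces a morphism $\delta:\sK_O\{-r\}\to\sK$ over $U$ such that
\begin{equation}\label{eq delta}
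\rho(w)\circ\delta=\delta\circ w_*\qquad\text{and}\qquad\gamma\circ\delta=e.
\end{equation}
For the second equality, note that the section $\cZ^\circ_\pi\to\cS_\pi^\circ$ induces on $f_!f^!\QQ$ the inverse of the isomorphism used in Proposition \ref{prop HN}. The equality is then the self-intersection formula for $\cS^\circ_\pi\hookrightarrow\cP_U$ (see \cite{DJK,Khan}), as these substacks are pairwise disjoint.

Extend $\delta$ to $A'_n$ by Lemma \ref{lemma pure}, and pull everything back to the fibre over a geometric generic point $\eta$ of $\fc_O$. For $O'\neq O$, either $\fc_{O'}\subsetneq\fc_O$, in which case $(\sK_{O'})_\eta=0$, or \eqref{eq negligible} applies. On this fibre we therefore have
\[ \delta=\sigma_O\delta'\ \text{ for some }\delta',\qquad\text{and}\qquad\rho(w)\sigma_O=\sigma_O\rho_O(w). \]
By \eqref{eq delta}, we get $\tau\delta'=e$ and $\rho_O(w)\delta'=\delta'w_*$. Together with \eqref{eq euler}, this gives
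\[ \tau\rho_O(w)\tau^{-1}e=\tau\delta'w_*=ew_*=w_\sharp e. \]
Since $e$ has a section, we conclude that $\tau\rho_O(w)\tau^{-1}=w_\sharp$ over $\eta$. By Corollary \ref{cor sp}, the isomorphism $\spe(\tau)$ carries $\rho_O$ to the action $w\mapsto\spe(w_\sharp)$ in $\bDM(A'_n)$.

\smallskip
\noindent\emph{Step 4: conclusion.}
The last action permutes the summands $\sK_\pi$ transitively, so it is induced from the action of the stabiliser $W_a$ on one of them. On $W_a$, the character $\varepsilon(-,\pi)$ equals $\varepsilon_a$. Indeed, when two blocks with $n_J=m$ are exchanged, each block lying between them contributes the same sign twice, and what remains is $(-1)^{\ell'm^2}=(-1)^{\ell'm}$.

For $w\in W_a$, the morphism $w_*$ over $\eta$ is the convolution of the relabelling morphisms $\sK_J\to\sK_{wJ}$, followed by a permutation of the factors. Each of these relabelling morphisms is defined over $A^\circ_{n_J}$. We can extend them separately and convolve the extensions, and by Corollary \ref{cor sp} the result represents $\spe(w_*)$. Hence $\sK_\pi$ with the action $\spe(w_*)$ is $\Conv_m\sP_{m,md/n}^{\boxplus a_m}$ with its natural action of $W_a$.
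\end{proof}

\section{Hecke modifications and independence of the degree}

Let $N^\circ_{n,d}$ be the coarse moduli space of $\cP^\circ_{n,d}$, and let $g_d:N^\circ_{n,d}\to A_n^\circ$ be its Hitchin map. The action of $W$ descends to $N_{n,d}^\circ$.

\begin{prop}\label{prop hecke}
For all $d\in\ZZ$, there is a $W$-equivariant isomorphism $g_{d*}\QQ\simeq g_{d+1,*}\QQ$ in $\DM(A_n^\circ)$. Consequently, $\sP_{n,d}\simeq\sP_{n,1}$ as $W$-equivariant objects of $\bDM(A'_n)$.
\end{prop}
\begin{proof}
Let $S=A_n^\circ\times_{\fc_n}\AA^I$, which is a $W$-torsor over $A^\circ_n$, and let $\Gamma\to S$ be the family of spectral curves. Each fibre is \'etale over $C$ near $\Sigma$. It is thus generically reduced, and hence reduced, being a divisor on a smooth surface. A non-trivial factorisation of its equation would give, by the residue theorem, a non-empty proper subset of the eigenvalues with sum zero. Hence the fibres are geometrically integral. The eigenvalues define sections $y_\alpha$ ($\alpha\in I$) of the smooth locus of $\Gamma\to S$, and $W$ permutes them.

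By the spectral correspondence \cite{BNR}, $N^\circ_{n,d}$ is the moduli space of rank one torsion-free sheaves of a fixed degree on the fibres of $\Gamma\to S$. The group scheme $\Pic^0(\Gamma/S)$ is smooth of finite type with connected fibres, and it acts on $N^\circ_{n,d}$ by tensor product. Tensoring with $\cO(y_\alpha)$ defines isomorphisms
\[ z_\alpha:N^\circ_{n,d}\to N^\circ_{n,d+1}\qquad\text{with}\qquad wz_\alpha w^{-1}=z_{w\alpha}. \]
Therefore the morphism
\[ \Phi:=\sum_{\alpha\in I}(z_\alpha)_*:g_{d*}\QQ\to g_{d+1,*}\QQ \]
is $W$-equivariant. Fix $\beta\in I$. As the fibres of $\Gamma$ are integral, $\cO(y_\alpha-y_\beta)$ is a section of $\Pic^0(\Gamma/S)$, and $z_\beta^{-1}z_\alpha$ is the translation by this section. By Lemma \ref{lemma unipotent}, pushed forward from $S$ to $A_n^\circ$, the endomorphism $(z_\beta)_*^{-1}\Phi$ is a sum of $|I|$ commuting unipotent automorphisms. It thus differs from $|I|\cdot\id$ by a nilpotent endomorphism, and so $\Phi$ is invertible.

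For the second statement, fix $x\in\Sigma$. The line bundle $\det(E_x)$ defines a morphism $\cP^\circ_{n,d}\to N^\circ_{n,d}\times B\GG_m$, which is $W$-equivariant for the trivial action on $B\GG_m$. It is a $\mu_n$-gerbe, so with rational coefficients it gives an equivariant isomorphism
\[ f_!\QQ_{\cP^\circ_{n,d}}\simeq g_{d*}\QQ\otimes M(B\GG_m)\{1\}. \]
Applying Corollary \ref{cor sp} to $\Phi\otimes\id$ and its inverse, we obtain $\sP_{n,d}\simeq\sP_{n,d+1}$ for all $d$.
\end{proof}

\section{The stack of Higgs bundles}

The first two parts of Theorem \ref{main thm} now follow by applying the functor $\Theta$. Since $\cH_{m,1}\simeq M_{m,1}\times B\GG_m$, we have
\[ \sH_{m,1}\simeq h_*\QQ_{M_{m,1}}\{\ell\tbinom m2+1\}\otimes M(B\GG_m). \]

\begin{thm}\label{thm higgs}
For all $n>0$ and $d\in\ZZ$, the motive $\sH_{n,d}$ is pure, and in $\DM(A_n)$ we have
\[ \sH_{n,d}\simeq\bigoplus_{a\in\Lambda(n,d)}\ \Conv_m\sS^{a_m}(\sH_{m,1}). \]
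\end{thm}
\begin{proof}
The restriction of $\psi$ to $W_a$ is the analogous character $\psi$ on each factor $W_m$. On $S_{a_m}$ it is $\sgn^{|D'|m}$, because exchanging two blocks with $n_J=m$ is a product of $m$ transpositions over each point of $\Sigma$. Hence $\psi\varepsilon_a$ restricts to $\sgn^{\ell m}$ on $S_{a_m}$. By \eqref{eq theta}, Theorem \ref{thm equivariant} and Frobenius reciprocity, we obtain
\[ \iota_*\sH_{n,d}\simeq\bigoplus_{a\in\Lambda(n,d)}\ \Conv_m\sS^{a_m}\big(\Theta(\sP_{m,md/n})\big) \]
in $\bDM(A'_n)$, where $\sS^{a_m}$ again denotes the $\sgn^{\ell m}$-component of the convolution power.

The set $\Lambda(m,1)$ has one element, so in rank $m$ and degree $1$ this formula reads $\iota_*\sH_{m,1}\simeq\Theta(\sP_{m,1})$. By Proposition \ref{prop hecke}, we have $\Theta(\sP_{m,md/n})\simeq\Theta(\sP_{m,1})$. Since $\iota_*$ commutes with convolution, the two sides of the theorem have isomorphic images in $\bDM(A'_n)$. By Lemma \ref{lemma lift}, they have isomorphic images in $\DM(A'_n)$, and we apply $\iota^*$. The right-hand side is pure, as $M_{m,1}$ is smooth and is proper over $A_m$.
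\end{proof}

In coprime degree, the same argument works without the factor $M(B\GG_m)$.

\begin{thm}\label{thm coprime}
If $n$ and $d$ are coprime, then $h_*\QQ_{M_{n,d}}\simeq h_*\QQ_{M_{n,1}}$ in $\DM(A_n)$.
\end{thm}
\begin{proof}
Here $I$ is the only block, so $\cP=\cN_I$. The moduli space $M'_{n,d}$ of $\cH'_{n,d}$ has a universal family. This gives a residue map $M'_{n,d}\to[\fg/G]^\Sigma$, along which $\nu^\Sigma$ pulls back to $N_I\to M'_{n,d}$. Let $X_d\in\DM(A'_n)$ be the pushforward of $\QQ_{N_I}$. As in \S\ref{sec springer}, it has a $W$-action extending the one on $g_{d*}\QQ$, and
\[ \Theta(X_d)\simeq\iota_*h_*\QQ_{M_{n,d}}\{-|D'|\tbinom n2\}. \]
The motives $X_d$ and $X_1$ are $\ft_I$-smooth, so they are equivariantly isomorphic in $\bDM(A'_n)$ by Proposition \ref{prop hecke} and Corollary \ref{cor sp}. We conclude by applying $\Theta$ and Lemma \ref{lemma lift}.
\end{proof}

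\begin{rmk}
The exterior powers are already visible for $C=\PP^1$ and $L=\cO(1)$. Here $\cH_{2,0}=[\mathfrak{gl}_2^{\oplus2}/\GL_2]$, $M_{1,1}=\AA^2$ and $M_{2,1}=\AA^5$. On point counts over $\mathbb F_q$, the isomorphism $\sH_{2,0}\simeq\sH_{2,1}\oplus\wedge^2\sH_{1,1}$ becomes
\[ \frac{q^6}{(q-1)(q^2-1)}=\frac{q^4}{q-1}+\frac{q^4}{(q-1)(q^2-1)}. \]
\end{rmk}

\section{The stack of one-dimensional sheaves on the plane}

Let $\cM_{n,\chi}$ be the stack of semistable sheaves on $\PP^2_k$ with Hilbert polynomial $nt+\chi$, and let $h:\cM_{n,\chi}\to B_n:=|\cO(n)|$ be the Fitting support map. For $\chi=1$, this stack is the product of $B\GG_m$ with a smooth projective variety. We put
\[ \sG_{n,\chi}:=h_!\QQ\{\tbinom n2\}\in\DM(B_n). \]
We define $\boxplus$ using addition of divisors, and $\sS^a$ as in the introduction with $\ell=1$. The corresponding $\chi$-independence statement in cohomology was conjectured by Bousseau \cite{Bousseau} and proved over $\CC$ in \cite{MS}.

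\begin{thm}\label{thm plane}
For all $n>0$ and $\chi\in\ZZ$, we have in $\DM(B_n)$
\[ \sG_{n,\chi}\simeq\bigoplus_{a\in\Lambda(n,\chi)}\ \Conv_m\sS^{a_m}(\sG_{m,1}). \]
\end{thm}
\begin{proof}
Let $Y$ denote the right-hand side. Fix $o\in\PP^2(k)$, so that $\PP^2\setminus\{o\}$ is the total space of $L=\cO_{\PP^1}(1)=\omega_{\PP^1}(D)$, where $D$ consists of three rational points. The open subset of $B_n$ of curves avoiding $o$ is $A_n$, and over it the spectral correspondence identifies $\cM_{n,\chi}$ with $\cH_{n,\chi-n}$. We have $\Lambda(n,\chi-n)=\Lambda(n,\chi)$, and $\cH_{m,1-m}\simeq\cH_{m,1}$ by twisting with $\cO(1)$. Thus Theorem \ref{thm higgs} gives the isomorphism over $A_n$.

Consider the surjective morphism $q:\GL_3\times A_n\to B_n$ given by the action. The support maps and addition maps are $\GL_3$-equivariant, so we obtain an isomorphism $u:q^*\sG_{n,\chi}\to q^*Y$. As $q^*$ is conservative, it suffices to show that $u$ comes from a morphism over $B_n$.

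The motive $Y$ is a direct factor of a sum $Y'$ of motives $g_*\QQ_Z\{i\}$. Here $g:Z\to B_n$ runs through finitely many morphisms from smooth connected projective varieties, $i$ is bounded below, and each $i$ occurs finitely often. For a smooth $B_n$-variety $V$ and fixed integers $b,c$, the motivic cohomology $H^{2i+b}(V\times_{B_n}Z,\QQ(i+c))$ vanishes for $i\gg0$. Hence this sum is also a product, and the same holds after applying $q^*$. It is therefore enough to prove that
\[ q^*:\Hom(\sG_{n,\chi},g_*\QQ_Z\{i\})\to\Hom(q^*\sG_{n,\chi},q^*g_*\QQ_Z\{i\}) \]
is surjective.

By adjunction and base change, the source is a Borel--Moore homology group of the quotient stack $\fX=\cM_{n,\chi}\times_{B_n}Z$, and it is one of the rational Chow groups of $\fX$ (see \cite[\S2]{Khan}). The map $q^*$ is the flat pullback to $\fX\times_{B_n}(\GL_3\times A_n)$. Now $(\gamma,b)\mapsto(\gamma,\gamma b)$ identifies $\GL_3\times A_n$, as a $B_n$-scheme, with an open subset of $\AA^9\times B_n$. So this pullback is surjective by homotopy invariance and localisation for Chow groups.
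\end{proof}

\end{document}
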